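\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Sc}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\expec}[1]{\mathbb E\left[#1\right]}
\newcommand{\pr}[1]{\mathbb P\left[#1\right]}
\newcommand{\var}[1]{\mathrm{Var}\left[#1\right]}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Poincar\'e inequalities and the jamming limit]{Optimal Poincar\'e inequalities for random sequential adsorption and the jamming limit in high dimension}
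\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let translates of a convex body in $\R^d$ be deposited by random sequential adsorption (RSA). The known functional inequalities for this model are inherited from the Poisson input through a stabilization radius, and they carry no information when $d$ is large. We prove a curvature identity for the adsorption dynamics and deduce a Poincar\'e inequality whose constant is asymptotically optimal as $d\uparrow\infty$, uniformly over all convex bodies. It holds up to time $e^{(1-o(1))\Lambda}$, where $e^{-\Lambda}$ is the volume of the polar projection body of the exclusion region. On this whole range the density at time $t$ is $\log(1+t)+o(1)$, whereas the peak of the structure factor grows like an explicit power of $t$. In particular, the jamming limit is at least $(1-o(1))\Lambda$ solids per exclusion volume, and randomly parked cubes cover a fraction at least $(1-o(1))2^{-d}d\log d$ of space. The uniform state is linearly unstable, and the proof closes because $\min\frac{\sin x}x>-\frac14$. We do not prove a matching upper bound at saturation.
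\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In random sequential adsorption, translates of a convex body $\Sc\subset\R^d$ arrive at Poisson positions and times, and each one is kept unless it overlaps a translate kept earlier. The density reached at infinite time is the jamming limit, which exists by a theorem of Penrose~\cite{Penrose}. Gaussian fluctuations were established by Schreiber, Penrose, and Yukich~\cite{SPY}. Duerinckx and Gloria~\cite{DG} encoded the underlying stabilization in multiscale first- and second-order Poincar\'e inequalities, and used them to analyze the approximation of the jamming limit on a torus. These results concern a fixed body in a fixed dimension. They give neither the size of the jamming limit nor that of the fluctuations.

The size of the jamming limit is the oldest question in the subject. R\'enyi~\cite{Renyi} computed it for $d=1$, and Pal\'asti~\cite{Palasti} raised the problem for cubes in higher dimension. For symmetric bodies, saturation trivially forces a covered fraction of at least $2^{-d}$. For balls, Torquato, Uche, and Stillinger~\cite{TUS} argued for the order $2^{-d}d$, while the order $2^{-d}d\log d$ has also been suggested; see~\cite{ZT,DK}. The purpose of this article is to develop a functional inequality that is precise enough to follow RSA in high dimension, for every convex body.

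\medskip

Let $K$ be the interior of $\Sc-\Sc$, normalized to have unit volume, and let the input have unit rate. Two affine invariants govern the process:
\[\lambda:=-\min\widehat{\mathbf 1_K}\in(0,0.2173),\qquad\Lambda:=\log\frac1{|\Pi^*K|},\]
where $\Pi^*K$ is the polar projection body. Up to $O(d)$, the quantity $\Lambda$ ranges from $\frac12d\log d$ for balls to $d\log d$ for cubes. For all times $t$ with $1\le\log(1+t)\le\Lambda-2d\log\log d$, we prove the following as $d\uparrow\infty$.
\begin{itemize}
\item On large tori, the packing satisfies a Poincar\'e inequality with respect to the insertion of one solid, up to a negligible additive term. The optimal constant is asymptotic to $\frac1{2\lambda}((1+t)^{2\lambda}-1)$, cf.\ Theorem~\ref{th:main}.
\item On $\R^d$, the number of solids per unit volume is $\log(1+t)+o(1)$. The covered fraction at saturation therefore satisfies
\begin{equation}\label{eq:intro}
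\varphi(\Sc)\ \ge\ (1-o(1))\,\frac{|\Sc|}{|\Sc-\Sc|}\,\Lambda,
\end{equation}
cf.\ Theorem~\ref{th:jam}. For cubes this reads $\varphi\ge(1-o(1))2^{-d}d\log d$.
\item The maximum of the structure factor is asymptotic to $\frac{(1+t)^{2\lambda}-1}{2\lambda\log(1+t)}$. For cubes it reaches $d^{(0.434\ldots)d}$, so that the packing is very far from a Poisson process although its density follows the mean-field law.
\end{itemize}

\medskip

Let us describe the difficulty heuristically. The mean-field equation for the vacant set is $\partial_tv=-v\,(\mathbf 1_K*v)$. Around its uniform solution, the relative amplitude of the Fourier mode $k$ is multiplied by $(1+t)^{-\widehat{\mathbf 1_K}(k)}$. This is a dynamical version of the Kirkwood instability, known for hard cubes in equilibrium~\cite{Kirkpatrick}. For cubes the amplification becomes superexponential in $d$, while the corrections to mean field are only exponentially small. One has to show that these corrections do not feed the unstable modes. Such modes occupy a volume of about $d^{-d/2}$, so that their natural amplitude is $d^{-d/4}$. As $t\le d^d$, there is room precisely because $\lambda<\frac14$. Arguments that count causal chains cannot see this: they replace $t^\lambda$ by $t$, and the chains fill the available volume at $t\approx d^{d/2}$.

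Our proof couples two implications, which are carried out in Section~\ref{sec:poinc}.
\begin{itemize}
\item \emph{Equidistribution implies a Poincar\'e inequality.} An exact identity bounds the growth of gradients along the dynamics by the \emph{least} eigenvalue of the exclusion operator on the vacant set. If that set is well distributed, this eigenvalue is at least $-\lambda-o(1)$.
\item \emph{The Poincar\'e inequality implies equidistribution.} It controls averages of the vacant set over $d^{9/10}$ steps of the random walk with increments in $K$. Martingale estimates then pass this control down to a single step.
\end{itemize}
Section~\ref{sec:appl} transfers the results to $\R^d$.

\medskip

The identity is of Bakry--\'Emery type~\cite{BE}. Related identities for \emph{reversible} birth and death dynamics appear in~\cite{BCDP,KKO}, and the role of the least eigenvalue for the hard-core model is the subject of~\cite{CCCYZ,GJMPPS}. The martingale estimates are in the spirit of the analysis of random greedy algorithms~\cite{BB}. Packings of density $(1-o(1))2^{-d-1}d\log d$ were constructed by Campos, Jenssen, Michelen, and Sahasrabudhe~\cite{CJMS} for balls, and by Schildkraut~\cite{Schildkraut} for symmetric bodies. They use a nibble in which degrees are corrected at each round, so that the instability does not arise. The use of the polar projection body to bound overlaps is taken from~\cite{Schildkraut,Schmuck}.

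We expect~\eqref{eq:intro} to be an asymptotic equality. Indeed, for balls and for cubes, $\Lambda$ is to leading order the density at which independent translates of $K$ cover space~\cite{BGLPS}. We do not prove this: our two-sided estimates stop at $\log t\approx\Lambda$, where single components of the vacant set start to carry a non-negligible share of the local adsorption rate.

\bigskip

{\bf Notation.}
\begin{itemize}
\item The dimension $d$ is larger than a universal constant, and $\ell:=d\log d$. The constants $C$, and those implicit in $O(\cdot)$, are universal.
\item $|\cdot|$ denotes volume or Euclidean norm, and $\hat\phi(k):=\int\phi(x)e^{-2\pi ik\cdot x}dx$.
\item $\kappa:=\mathbf 1_K$, its $j$-fold convolution is $\kappa_j$, and $g:=\kappa_2$. We set $\Kc\phi:=\kappa*\phi$ and $\phi^x:=\phi(\cdot-x)$.
\item For a weight $w$ we write $w(\phi):=\int\phi w$ and $w(B):=\int_Bw$. The spatial mean of a function $\phi$ on a torus is $\bar\phi$.
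\end{itemize}

\section{Poincar\'e inequalities for the adsorption dynamics}\label{sec:poinc}

\subsection{Setting}
Two translates $x+\Sc$ and $y+\Sc$ overlap if and only if $x-y\in K$. The model is invariant under linear maps. By John's theorem we may thus assume that $|K|=1$ and that $K$ lies in the centered ball of radius $d/2$. The polar projection body $\Pi^*K$ is the unit ball of the norm $x\mapsto|x|\,\mathrm{vol}_{d-1}(P_{x^\perp}K)$. We define $\lambda,\Lambda$ as in the introduction and set
\[T:=\Lambda-2d\log\log d.\]
The following classical facts are collected in Appendix~\ref{app}.

\begin{lem}\label{lem:geom}$ $
\begin{enumerate}[(i)]
\item $0<\lambda\le\lambda_*:=-\min_x\frac{\sin x}x=0.2172\ldots$
\item $\frac12\ell-Cd\le\Lambda\le\ell$.
\item For $0<a<1$, the set $C_a:=\{g\ge a\}\subset2K$ is convex and symmetric, and $|C_a|\le(\log\frac1a)^de^{-\Lambda}$.
\item $\sup\kappa_j\le(e/j)^{d/2}$ for integers $j\ge2$, and $\int g^q\le(e/q)^{d/2}$ for real $q\ge2$.
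\end{enumerate}
\end{lem}

In this section we work on the torus $\T:=\R^d/R\Z^d$ with $d^3\le R\le e^{d^4}$, and we set
\[\lambda_R:=-\min_{k\in R^{-1}\Z^d}\hat\kappa(k)\ \in\ (0,\lambda].\]
We fix a minimizer $k_*\ne0$ and let $u(x):=\cos(2\pi k_*\cdot x)$, so that $\Kc u=-\lambda_Ru$.

A packing is a set $\xi\subset\T$ such that $z-z'\notin K$ for all distinct $z,z'\in\xi$. It has at most $2^d|\T|$ points, and its vacant set is $V(\xi):=\T\setminus(\xi+K)$. For a bounded measurable function $Z$ of the packing, define
\[D_xZ(\xi):=Z(\xi\cup\{x\})-Z(\xi)\quad\text{for $x\in V(\xi)$},\qquad LZ(\xi):=\int_{V(\xi)}D_xZ(\xi)\,dx.\]
RSA is the Markov process with the bounded generator $L$, started from the empty set. We use logarithmic time: $\xi_s$ denotes the packing at time $t=e^s-1$, and
\[V_s:=V(\xi_s),\qquad w_s:=e^s\mathbf 1_{V_s},\qquad\gamma_s:=\Kc w_s-1.\]
New points thus appear with intensity $w_s(z)\,dz\,ds$. We write $\langle\cdot,\cdot\rangle_s$ and $\|\cdot\|_s$ for the scalar product and norm of $\mathrm L^2(w_s\,dx)$. On this space, the \emph{exclusion operator}
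\[A_sf:=\Kc(w_sf)\]
is self-adjoint, and its norm is at most $\sup\Kc w_s$ by Schur's test.

\subsection{A curvature identity}
The next result uses neither convexity nor the size of the dimension.

\begin{prop}\label{prop:curv}
Fix $s>0$ and a bounded measurable $Z$. For $0\le r\le s$, set
\[Z_r:=e^{(e^s-e^r)L}Z,\qquad f_r(x):=D_xZ_r(\xi_r),\qquad\Ec(r):=\expec{\|f_r\|_r^2}.\]
Then $\var{Z(\xi_s)}=\int_0^s\Ec(r)\,dr$, and
\begin{equation}\label{eq:curv}
\Ec'(r)=\expec{\langle f_r,(2A_r-\gamma_r)f_r\rangle_r}+\expec{\iint_{x-y\notin K}\big(D_xD_yZ_r(\xi_r)\big)^2w_r(x)w_r(y)\,dxdy}.
\end{equation}
Moreover, for every bounded deterministic function $\psi$ on $\T$,
\begin{equation}\label{eq:lin}
\tfrac d{dr}\expec{\langle f_r,\psi\rangle_r}=\expec{\langle f_r,(A_r-\gamma_r)\psi\rangle_r}.
\end{equation}
\end{prop}

\begin{proof}
The variance formula is the It\^o isometry for the martingale $Z_r(\xi_r)$. Next, write $x\sim y$ if $x-y\in K$, and let all integrals run over $V(\xi)$. Inserting $x$ removes from the vacant set exactly the points $y\sim x$, hence
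\[D_xLZ=\int_{y\not\sim x}D_xD_yZ\,dy-\int_{y\sim x}D_yZ\,dy.\]
For the same reason,
\[L\int(D_xZ)^2dx=\iint_{x\not\sim y}\Big(2D_xZ\,D_xD_yZ+(D_xD_yZ)^2\Big)-\iint_{x\sim y}(D_xZ)^2.\]
The mixed terms cancel when the two formulas are combined:
\[L\int(D_xZ)^2-2\int D_xZ\,D_xLZ=\iint_{x\not\sim y}(D_xD_yZ)^2+\iint_{x\sim y}\Big(2D_xZ\,D_yZ-(D_xZ)^2\Big).\]
In logarithmic time the generator is $e^rL$, and $\partial_rZ_r=-e^rLZ_r$. Differentiating $\Ec(r)=e^r\,\mathbb E[\int(D_xZ_r)^2(\xi_r)\,dx]$ therefore yields~\eqref{eq:curv}. In the same way,~\eqref{eq:lin} follows from
\[L\int\psi(x)D_xZ-\int\psi(x)D_xLZ=\iint_{x\sim y}\psi(x)(D_yZ-D_xZ).\qedhere\]
\end{proof}

\subsection{The optimal inequality}
We now state the main result. Set
\[c_R(s):=\int_0^se^{2\lambda_Rr}dr=\frac{e^{2\lambda_Rs}-1}{2\lambda_R},\qquad\e_d:=\exp(-d^{9/10}).\]

\begin{theor}\label{th:main}
There is a universal $d_0$ such that the following holds for all $d\ge d_0$, all convex bodies $\Sc\subset\R^d$, all $d^3\le R\le e^{d^4}$, and all $0\le s\le T$.
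\begin{enumerate}[(i)]
\item \emph{Vacancy:} $|e^s\,\pr{0\in V_s}-1|\le\e_d$.
\item \emph{Poincar\'e inequality:} for all bounded measurable $Z$,
\[\var{Z(\xi_s)}\le(1+\e_d)\,c_R(s)\,\expec{\int_\T\big(D_xZ(\xi_s)\big)^2w_s(x)\,dx}+e^{-d^{10}}\sup Z^2.\]
\item \emph{Optimality:} if $s\ge1$, the function $Z(\xi):=\sum_{z\in\xi}u(z)$ satisfies
\[\var{Z(\xi_s)}=(1+O(\e_d))\,c_R(s)\,\tfrac12|\T|.\]
In addition, $Z(\xi_s)/\var{Z(\xi_s)}^{1/2}$ converges in law to a standard Gaussian along any sequence of such data with $d\uparrow\infty$.
\end{enumerate}
\end{theor}

\begin{rem}
By~(i), the function in~(iii) achieves equality in~(ii) up to a factor $1+O(\e_d)$. The additive term in~(ii) is immaterial for sums of bounded terms over the packing, since $|\T|\le e^{d^5}$.
\end{rem}

Three examples show the range of the parameters.
\begin{enumerate}[(A)]
\item \emph{Ellipsoids} minimize $\Lambda$, with $\Lambda=\frac12\ell+O(d)$.
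\item \emph{Cubes.} Here $\Pi^*K$ is the unit ball of the norm $\sum_i|x_i|$, so $\Lambda=\log(d!/2^d)=\ell+O(d)$. Moreover $\hat\kappa(k)=\prod_i\frac{\sin\pi k_i}{\pi k_i}$, so $\lambda=\lambda_*$. Cubes thus combine the longest time range with the strongest instability.
\item \emph{Cylinders.} For the product of a $j$-dimensional ball and a $(d-j)$-dimensional cube, the norms of the two factors add up, and $\Lambda=(d-\frac j2)\log d+O(d)$.
\end{enumerate}

\subsection{Regular times}\label{sec:reg}
The proof uses the parameters
\[\alpha:=d^{-30},\quad\sigma:=\exp(-d^{19/20}),\quad\delta:=\sigma^{1/6},\quad\eta:=20^{-d},\quad\zeta:=11^d\eta^2,\quad m:=\lceil d^{9/10}\rceil.\]
Lemma~\ref{lem:geom}(iii) gives $e^T|C_\alpha|\le(30/\log d)^d$. Lemma~\ref{lem:geom}(iv) with $q=d^{1/20}$ gives $|C_\sigma|\le\sigma^{-q}\int g^q\le e^d(e/q)^{d/2}$. Therefore
\begin{equation}\label{eq:vol}
e^T|C_\alpha|\le\eta^4,\qquad|C_\sigma|\le\eta^4.
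\end{equation}
The points that are unusually close to the packing form the sets $B^a_s:=\xi_s+C_a$, for $a\in\{\alpha,\sigma\}$, which increase with $s$. Let $\Phi$ be the family of test functions
\[\phi=\kappa^x\chi,\qquad\chi\in\big\{\kappa^y,\ \kappa_2^y,\ \tfrac12(1+u),\ \tfrac12(1-u),\ u^2\big\},\qquad x,y\in\T.\]
They all take values in $[0,1]$.

\begin{defin}
A time $s$ is \emph{regular} if the following properties hold.
\begin{enumerate}[(a)]
\item $\gamma_s\le\delta$ on $\T$, $\ \gamma_s\ge-\delta$ outside $B^\sigma_s$, and $\gamma_s\ge-d^{-2}$ outside $B_s^\alpha$.
\item $w_s(x+C_\sigma)\le\eta^2$ for all $x$.
\item $w_s(\phi)\le(1+3\ell\delta)\int\phi+\eta$ for all $\phi\in\Phi$.
\end{enumerate}
We denote by $\tau$ the infimum of the times that are not regular, and set $p(s):=\pr{\tau\le s}$.
\end{defin}

Since $w_0=1$, we have $p(0)=0$. At regular times, $|\gamma_s|\le1$ and $\Kc w_s\le2$. The sets $z+\frac12K$, $z\in\xi_r$, are disjoint, so a translate of $5K$ contains at most $11^d$ points of $\xi_r$. Consequently, if $s\le T$ is regular, then for all $x$ and $r$,
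\begin{equation}\label{eq:bad}
w_s\big(B_r^\sigma\cap(x+3K)\big)\le\zeta,\qquad|B_r^\sigma\cap(x+3K)|\le\zeta,\qquad w_s\big(B^\alpha_r\cap(x+3K)\big)\le\eta^3.
\end{equation}
In particular, if $|\psi|\le b$ outside $B_s^\sigma$ and $|\psi|\le2$ everywhere, then
\begin{equation}\label{eq:smooth}
|\Kc\psi|\le2b+2\zeta\quad\text{and}\quad|\Kc(w_s\psi)|\le2b+2\zeta\qquad\text{on all of $\T$}.
\end{equation}

Property~(c) is only an upper bound. Together with~(a), it nevertheless determines the following kernels in $\mathrm L^1$, and this is enough to bound the spectrum of $A_s$ from below.

\begin{lem}\label{lem:spec}
Let $r,s\le T$ be regular. For $j=1,2$, the kernel
\[E^j_s(x,y):=w_s(\kappa^x\kappa_j^y)-\kappa_{j+1}(x-y)\]
is bounded by $2$ in absolute value, vanishes unless $x-y\in3K$, and satisfies
\begin{equation}\label{eq:row}
\int|E_s^j(x,y)|\,w_r(y)\,dy\le\begin{cases}6&\text{for all $x$},\\C\ell\delta&\text{for $x\notin B_s^\sigma$}.\end{cases}
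\end{equation}
Moreover, with $\e:=\delta^{1/7}$, we have as quadratic forms on $\mathrm L^2(w_s\,dx)$,
\begin{equation}\label{eq:spec}
2A_s-\gamma_s\ge-(2\lambda_R+\e).
\end{equation}
\end{lem}

\begin{proof}
The pointwise claims and the first bound in~\eqref{eq:row} follow from $\Kc w\le2$. The same inequality gives $w_r(x+3K)\le\int_{x+4K}\Kc w_r\le2\cdot4^d$. By~(c), the positive part of the kernel thus satisfies
\[\int E_s^j(x,y)_+\,w_r(y)\,dy\le6\ell\delta+2\cdot4^d\eta\le7\ell\delta.\]
By~(a) and~\eqref{eq:bad}, we have $\Kc^jw_r\ge1-2\delta$ outside $B_r^\sigma$. Hence, for $x\notin B_s^\sigma$,
\begin{align*}
\int E_s^j(x,y)\,w_r(y)\,dy&=w_s(\kappa^x\,\Kc^jw_r)-\Kc^{j+1}w_r(x)\\
&\ge(1-2\delta)(1-\delta-\zeta)-(1+\delta)\ \ge\ -5\delta.
\end{align*}
As $|E|=2E_+-E$, this proves~\eqref{eq:row}.

Now take $r=s$, write $A:=A_s$, and set $A^{(j)}f:=\Kc^j(w_sf)$. The operator $AA^{(j)}-A^{(j+1)}$ has kernel $E_s^j$ with respect to $w_s\,dy$. We apply Schur's test to two parts of this kernel. The part with $x\notin B_s^\sigma$ has row integrals at most $C\ell\delta$ and column integrals at most $6$. The part with $x\in B^\sigma_s$ has row integrals at most $6$ and, by~\eqref{eq:bad}, column integrals at most $2\zeta$. Since $\|A\|\le2$, we deduce
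\[\|A^2-A^{(2)}\|+\|A^3-A^{(3)}\|\le C(\ell\delta)^{1/2}.\]
On the other hand, $A^{(3)}+\lambda_RA^{(2)}\ge0$ by Parseval's identity for $w_sf$, because $\hat\kappa^2(\hat\kappa+\lambda_R)\ge0$ on $R^{-1}\Z^d$. It follows that $A^2(A+\lambda_R)\ge-C(\ell\delta)^{1/2}$. If $-\lambda_R-\theta$ lies in the spectrum of $A$ with $\theta>0$, this forces $\theta^3\le C(\ell\delta)^{1/2}$. As $\gamma_s\le\delta$, we obtain~\eqref{eq:spec}.
\end{proof}

We turn to the noise. For a bounded function $\phi\ge0$, the dynamics gives
\begin{equation}\label{eq:dyn}
w_s(\phi)=\int\phi-\int_0^sw_r(\phi\gamma_r)\,dr+M_s^\phi,
\end{equation}
where $M^\phi$ is the compensated sum of the jumps $-w_{r-}(\phi\kappa^z)$ caused by the points $z$ accepted at times $r$. We abbreviate $N_s(x):=M_s^{\kappa^x}$.

\begin{lem}\label{lem:noise}
There is an event $\mathcal G$ of probability at least $1-e^{-d^{20}}$ on which, for all $s\le\tau\wedge T$, $x\in\T$, and $\phi\in\Phi$,
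\begin{gather}
M_s^\phi\le\delta\textstyle\int\phi+\tfrac14\eta,\qquad M_s^{\mathbf 1_{x+C_\sigma}}\le\tfrac14\eta^2,\qquad N_s(x)\le\delta^2,\label{eq:up}\\
N_s(x)\ge-\delta^2\quad\text{if $x\notin B_s^\sigma$},\qquad N_s(x)\ge-d^{-3}\quad\text{if $x\notin B_s^\alpha$}.\label{eq:low}
\end{gather}
\end{lem}

\begin{proof}
We use Freedman's inequality~\cite{Freedman} in its one-sided form: if a compensated jump process $M$ has jumps bounded \emph{above} by $b\ge0$ and predictable bracket at most $v$, then
\[\pr{\sup M\ge y}\le\exp\Big(-\frac{y^2}{2(v+by)}\Big).\]
(No lower bound on the jumps is needed in the exponential supermartingale, as $(e^x-1-x)/x^2$ is increasing.) All martingales below are stopped at $\tau\wedge T$.

\step1 A single test function.\\
Let $0\le\phi\le1$ and $X:=w_r(\phi)$. The bracket of $M^\phi$ grows at the rate
\[\int w_r(\phi\kappa^z)^2\,w_r(z)\,dz=\iint(\phi w_r)(x)\,(\phi w_r)(y)\,w_r(\kappa^x\kappa^y)\,dxdy.\]
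At regular times, $w_r(\kappa^x\kappa^y)\le\min\{2,\,2g(x-y)+\eta\}$. We separate the pairs with $x-y\in C_a$ from the others, and use~(b) for $a=\sigma$ and~\eqref{eq:vol} for $a=\alpha$. The rate is then at most
\begin{equation}\label{eq:rate}
\min\big\{3\sigma X^2+2\eta^2X,\ \ 3\alpha X^2+2\eta^4X\big\}.
\end{equation}
For $\phi\in\Phi$ and $y:=\delta\int\phi+\frac14\eta$, property~(c) gives $X\le4y/\delta$, so the bracket is at most $\delta y^2$. For $\phi=\mathbf 1_{x+C_\sigma}$ we have $X\le\eta^2$, so the bracket is at most $4\ell\alpha\eta^4$. For $\phi=\kappa^x$ we have $X\le2$, so the bracket is at most $13\ell\delta^6$. All jumps are nonpositive. Hence each bound in~\eqref{eq:up}, even with its right-hand side halved, fails with probability at most $e^{-d^{25}}$.

For $a\in\{\alpha,\sigma\}$, let $N^a(x)$ be the compensated sum of those jumps of $N(x)$ that are caused by points $z$ with $g(x-z)<2a$. These jumps have size at most $5a$, and the bracket is at most $13\ell\delta^6$. Freedman's inequality for $-N^a(x)$ shows that
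\[\inf N^\sigma(x)\ge-\tfrac12\delta^2\qquad\text{and}\qquad\inf N^\alpha(x)\ge-\tfrac12d^{-3},\]
except with probability $e^{-d^{25}}$. As long as no point $z$ with $g(x-z)\ge2a$ has been accepted, we have $N(x)\ge N^a(x)$.

\step2 Uniformity.\\
Let $\mathcal N\subset\T$ be a maximal set whose differences avoid $e^{-d^2}K$. It has at most $e^{2d^5}$ points, and each $x$ has some $x'\in\mathcal N$ with $x-x'\in e^{-d^2}K$. If $B$ is convex and symmetric and $v\in\theta B$, then $|B\triangle(B+v)|\le2d\theta|B|$. This applies to $K$, and also to $C_\sigma\supset\frac1{2d}K$. Replacing the points $x,y$ by their neighbors in $\mathcal N$ therefore changes each of our test functions by at most $Cd^2e^{-d^2}$ in $\mathrm L^1$, and changes $g(x-z)$ by at most the same amount. By~\eqref{eq:dyn}, for $s\le\tau\wedge T$,
\[|M_s^\phi-M_s^{\phi'}|\le3\ell e^\ell\|\phi-\phi'\|_{\mathrm L^1}.\]
The claim follows from Step~1 and a union bound over $\mathcal N\times\mathcal N$.
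\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
The argument has five steps. The first three show that regularity up to a given time propagates for one more unit of time.

\step1 Poincar\'e inequality with a defect.\\
Let $s\le T$ and use the notation of Proposition~\ref{prop:curv}. We drop the last term in~\eqref{eq:curv}, which is nonnegative. On the event $\{\tau>s\}$ we apply~\eqref{eq:spec}. On its complement we use $\|2A_r-\gamma_r\|\le3e^\ell$ and $\|f_r\|^2_r\le4e^\ell|\T|\sup Z^2$. This gives
\[\Ec'(r)\ge-(2\lambda_R+\e)\Ec(r)-12e^{2\ell}|\T|\,p(s)\sup Z^2.\]
Integrating backward from $s$, and then over $r\in[0,s]$, we find
\begin{align}
\Ec(r)&\le e^{\e\ell}e^{2\lambda_R(s-r)}\Ec(s)+e^{2d^5}p(s)\sup Z^2,\label{eq:grad}\\
\var{Z(\xi_s)}&\le e^{\e\ell}c_R(s)\,\expec{\|DZ(\xi_s)\|_s^2}+e^{2d^5}p(s)\sup Z^2.\label{eq:defect}
\end{align}

\step2 Concentration of large-scale averages.\\
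We show that for all $x$ and $s\le T$,
\begin{equation}\label{eq:LF}
\pr{|\Kc^{m+1}w_s(x)-\bar w_s|>\delta^2}\le e^{-d^{20}}+e^{5d^5}p(s).
\end{equation}
The quantity in question is $F:=w_s(\phi)$ with $\phi:=\kappa_{m+1}^x-|\T|^{-1}$. It is centered by translation invariance, and $|F|\le2e^\ell$. The support of $\kappa_{m+1}$ embeds in $\T$, so Lemma~\ref{lem:geom}(iv) gives
\[\sup|\phi|\le(e/m)^{d/2}\le e^{d/2}e^{-0.45\,\ell}.\]
We have $D_zF=-A_s\phi(z)$. If $s$ is regular, then $w_s(|\phi|)\le4$, and therefore
\[\sup_z|D_zF|\le2\sup|\phi|,\qquad\|DF\|_s^2\le4w_s(\phi^2)\le16\sup|\phi|.\]
By Lemma~\ref{lem:geom}(i)--(ii), the constant in~\eqref{eq:defect} satisfies
\[e^{\e\ell}c_R(s)\le2\ell\,e^{0.44\,\ell}.\]
This is the only place where the value of $\lambda_*$ matters. With $\beta:=e^{-d}$, we conclude that $\sup|DF|\le\beta$ and $e^{\e\ell}c_R(s)\|DF\|_s^2\le\beta^2$ on $\{\tau>s\}$. For a Lipschitz function $\chi$, the inequality~\eqref{eq:defect} then yields
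\begin{equation}\label{eq:chi}
\var{\chi(F)}\le\beta^2\,\mathbb E\Big[\operatorname*{ess\,sup}_{[F-\beta,F+\beta]}|\chi'|^2\Big]+e^{3d^5}p(s)\sup\chi(F)^2.
\end{equation}

We finish with the argument of Gromov and Milman~\cite{GM}. Put $p':=e^{4d^5}p(s)$. We may assume $p'\le\beta^2$, since~\eqref{eq:LF} is trivial otherwise. Then~\eqref{eq:chi} gives $\var F\le2\beta^2$, so that $\pr{F\le2\beta}\ge\frac12$. For $y\ge2\beta$, let $\chi$ vanish below $y$, equal $1$ above $y+2\beta$, and be affine in between. As $\var{\chi(F)}\ge\pr{\chi(F)=0}\pr{\chi(F)=1}$, we obtain
\[\tfrac12\pr{F\ge y+2\beta}\le\tfrac14\pr{F\ge y-\beta}+p'.\]
By iteration, $\pr{F\ge(3j+1)\beta}\le2^{-j}+4p'$ for all $j\ge0$. The same holds for $-F$, and the choice $j=\lfloor\delta^2/(4\beta)\rfloor$ proves~\eqref{eq:LF}.

\step3 From large scales to the scale of $K$.\\
For an integer $n\ge0$, let $\mathcal L_n$ be the event that $|\Kc^{m+1}w_r(x)-\bar w_r|\le\delta^2$ for all $x$ in the net $\mathcal N$ and all multiples $r\le n\wedge T$ of $\delta^2$. We claim that
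\begin{equation}\label{eq:prop}
\mathcal G\cap\mathcal L_n\ \subset\ \{\tau>(n+1)\wedge T\}.
\end{equation}
We work on $\mathcal G\cap\mathcal L_n$ and set $s_*:=\tau\wedge(n+1)\wedge T$. It suffices to prove (a)--(c) on $[0,s_*]$ with a uniform margin. Indeed, no point arrives during a short time after $s_*$, so that regularity then persists beyond $s_*$.

Let $s\le s_*$. Since $\gamma_r\ge-1$, the equation~\eqref{eq:dyn}, combined with regularity on $[0,s)$ and with~\eqref{eq:bad} and~\eqref{eq:up}, gives
\[w_s(x+C_\sigma)\le\eta^4+\ell(d^{-2}\eta^2+\eta^3)+\tfrac14\eta^2\le\tfrac12\eta^2.\]
Similarly, for $\phi\in\Phi$ and $I:=\int\phi$,
\[w_s(\phi)\le I+\ell\big(\delta(2I+\eta)+\zeta\big)+\delta I+\tfrac14\eta\le(1+3\ell\delta)I+\tfrac12\eta.\]
This settles~(b) and~(c).

For~(a), we write~\eqref{eq:dyn} with $\phi=\kappa^x$ as
\begin{equation}\label{eq:h}
\gamma_s=N_s-h_s,\qquad h_s:=\int_0^s\Kc(w_r\gamma_r)\,dr.
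\end{equation}
By~\eqref{eq:smooth} we have the a priori bound $|h_s|\le3\ell\delta$. For $s<s_*$ this gives $|N_s|\le2$, and Lemma~\ref{lem:noise} and~\eqref{eq:smooth} then give $|\Kc N_s|+|\Kc(w_sN_s)|\le C\delta^2$. Differentiating~\eqref{eq:h}, we get
\begin{equation}\label{eq:ode}
\partial_sh_s=-\Kc h_s+\varrho_s,\qquad\varrho_s:=\Kc(w_sN_s)-\int_0^s\!\int E_s^1(\cdot,y)\,\gamma_r(y)\,w_r(y)\,dy\,dr.
\end{equation}
The remainder is quadratically small. More precisely,~\eqref{eq:row} and~\eqref{eq:bad} show for $s<s_*$ that $|\varrho_s|\le1$ everywhere and that
\begin{equation}\label{eq:rho}
|\varrho_s|\le C\ell^2\delta^2\ \text{ outside $B^\sigma_s$},\qquad\text{hence}\qquad|\Kc\varrho_s|\le C\ell^2\delta^2\ \text{ on $\T$}.
\end{equation}

The operator $\Kc$ preserves spatial means, so $\partial_s\bar h_s=-\bar h_s+O(\ell^2\delta^2)$. It follows that $|\bar w_r-1|=|\bar N_r-\bar h_r|\le C\ell^2\delta^2$ for $r<s_*$. On $\mathcal L_n$, we deduce $|\Kc^{m+1}w_r-1|\le C\ell^2\delta^2$ at all net points and all grid times $r\le s_*-1$. This bound extends to all of $\T$ as in the proof of Lemma~\ref{lem:noise}. It extends to all $r\le s_*-2$ because $e^{-r}w_r$ is nonincreasing. Since $\Kc^mh_r=\Kc^mN_r-(\Kc^{m+1}w_r-1)$, we arrive at
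\begin{equation}\label{eq:Kmh}
|\Kc^mh_r|\le C\ell^2\delta^2\qquad\text{for $r\le s_*-2$}.
\end{equation}

We now iterate the integrated form of~\eqref{eq:ode} exactly $m$ times:
\[h_s=\sum_{j=0}^{m-1}(-1)^j\int_0^s\frac{(s-r)^j}{j!}\,\Kc^j\varrho_r\,dr+(-1)^m\int_0^s\frac{(s-r)^{m-1}}{(m-1)!}\,\Kc^mh_r\,dr.\]
In the sum we use~\eqref{eq:rho} and $B_r^\sigma\subset B_s^\sigma$. In the last term we use~\eqref{eq:Kmh} for $r\le s-2$, and the a priori bound for $r>s-2$. For all $s\le s_*$, this yields outside $B_s^\sigma$
\[|h_s|\le C\ell^{m+3}\delta^2+3\ell\delta\,\frac{2^m}{m!}\le\frac\delta{2\ell^2},\]
where we used that $m\log\ell=o(d^{19/20})$. Hence $|\gamma_s|\le\delta/\ell^2$ outside $B_s^\sigma$. Inserting this into the definition of $h$ and using~\eqref{eq:smooth}, we get $|h_s|\le\frac14\delta$ on all of $\T$. In view of~\eqref{eq:up},~\eqref{eq:low}, and~\eqref{eq:h}, property~(a) holds with $\delta$ and $d^{-2}$ halved. This proves~\eqref{eq:prop}.

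\step4 Proof of (i) and (ii).\\
Combining~\eqref{eq:prop} with Lemma~\ref{lem:noise} and with a union bound in~\eqref{eq:LF}, we find
\[p((n+1)\wedge T)\le e^{d^6}\big(e^{-d^{20}}+p(n\wedge T)\big).\]
Since $p(0)=0$ and $T+1\le d^2$, it follows that
\begin{equation}\label{eq:pT}
p(T)\le e^{-d^{19}}.
\end{equation}
Item~(ii) is now a consequence of~\eqref{eq:defect}. At regular times, $|\bar w_s-1|\le\sup|\Kc\gamma_s|\le3\delta$ by~\eqref{eq:smooth}. By translation invariance and~\eqref{eq:pT}, we obtain
\begin{equation}\label{eq:mean}
\expec{w_s(x)}=\expec{\bar w_s}=1+O(\delta)\qquad\text{for all $x$},
\end{equation}
which is~(i).

\step5 Proof of (iii).\\
Let $Z(\xi)=\sum_{z\in\xi}u(z)$ and $U:=\int u^2=\frac12|\T|$. Then $Z(\xi_s)$ is centered and $f_s=u$. By~\eqref{eq:mean}, $\mathbb E[\|u\|_r^2]=(1+O(\delta))U$. By~\eqref{eq:grad} and~\eqref{eq:pT},
\begin{equation}\label{eq:Eup}
\Ec(r)\le(1+C\ell\e)\,e^{2\lambda_R(s-r)}U.
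\end{equation}
If $r$ is regular, property~(c) with $\chi=\frac12(1\pm u)$ reads
\[\Kc w_r\pm A_ru\le(1+3\ell\delta)(1\mp\lambda_Ru)+2\eta.\]
With~(a), this gives $|(A_r-\gamma_r+\lambda_R)u|\le C\ell\delta$ outside $B^\sigma_r$. The same function is bounded by $C$ everywhere, and $w_r(B_r^\sigma)\le\zeta|\T|$ by averaging~\eqref{eq:bad} over $x$. Using~\eqref{eq:pT} on the irregular event, we deduce
\[\expec{\|(A_r-\gamma_r+\lambda_R)u\|_r^2}\le C(\ell\delta)^2U.\]
By~\eqref{eq:lin} and~\eqref{eq:Eup}, the function $J(r):=\expec{\langle f_r,u\rangle_r}$ thus satisfies
\[|J'+\lambda_RJ|\le C\ell\delta\,e^{\lambda_R(s-r)}U,\qquad J(s)=(1+O(\delta))U.\]
Hence $J(r)=(1+O(\ell^2\delta))e^{\lambda_R(s-r)}U$. Expanding the square and using~\eqref{eq:Eup} again,
\[\expec{\|f_r-e^{\lambda_R(s-r)}u\|_r^2}\le C\ell\e\,e^{2\lambda_R(s-r)}U.\]

The variable $Z(\xi_s)$ is the integral of $D_zZ_r(\xi_{r-})$ against the compensated measure of accepted points. Up to an error of variance at most $C\ell\e\,c_R(s)U$, it therefore equals the integral $Y$ of $e^{\lambda_R(s-r)}u(z)$ against that measure. The bracket of $Y$ is $\int_0^se^{2\lambda_R(s-r)}w_r(u^2)\,dr$. Its mean is $(1+O(\delta))c_R(s)U$, which proves the variance formula.

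Finally, integrating~(c) with $\chi=u^2$ over $x$ shows that the bracket is at most $(1+C\ell\delta)c_R(s)U$ on $\{\tau>T\}$, while the complement contributes negligibly to its mean. The ratio of the bracket to $c_R(s)U$ thus tends to $1$ in probability. The jumps are bounded by $e^{\lambda_Rs}$, whereas $c_R(s)U\ge e^{2\lambda_R(s-1)}U$ and $U\uparrow\infty$. The martingale central limit theorem~\cite{Rebolledo} concludes the proof.\qed

\section{Application to the jamming limit and to density fluctuations}\label{sec:appl}

We now consider RSA on $\R^d$, driven by a Poisson process of unit intensity on $\R^d\times\R_+$ as in~\cite{Penrose}. Let $\rho_s$ and $\rho_s^{(2)}(x)$ be the intensity and the two-point density of the centers accepted before time $t=e^s-1$. The structure factor is
\[S_s(k):=1+\frac1{\rho_s}\int_{\R^d}\big(\rho_s^{(2)}(x)-\rho_s^2\big)e^{-2\pi ik\cdot x}\,dx.\]
The jamming limit is $\mu:=\lim_{s\uparrow\infty}\rho_s$, and the covered fraction is $\varphi(\Sc)=\mu\,|\Sc|/|\Sc-\Sc|$.

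\begin{theor}\label{th:jam}
There is a universal $d_0$ such that, for all $d\ge d_0$, all convex bodies $\Sc\subset\R^d$, and all $1\le s\le\Lambda-2d\log\log d$,
\begin{gather}
|\rho_s-s|\le e^{-\sqrt d},\label{eq:dens}\\
\sup_{k\in\R^d}S_s(k)=\big(1+O(e^{-\sqrt d})\big)\,\frac{e^{2\lambda s}-1}{2\lambda s}.\label{eq:SF}
\end{gather}
In particular,
\begin{equation}\label{eq:jam}
\varphi(\Sc)\ge\frac{|\Sc|}{|\Sc-\Sc|}\,\big(\Lambda-2d\log\log d-1\big),
\end{equation}
and for cubes $\varphi\ge2^{-d}\big(d\log d-2d\log\log d-O(d)\big)$.
\end{theor}

\begin{proof}
We compare with the torus of side $R=e^{d^4}$, whose quantities are marked with a tilde, and then apply Theorem~\ref{th:main}.

\step1 Periodization error.\\
By the Mecke formula, $\rho_s$ is the integral over $[0,t]$ of the probability that a point added to the input at the origin is accepted. Likewise, $\rho_s^{(2)}(x)$ is the integral over $[0,t]^2$ of the probability that two points added at $0$ and $x$ are both accepted.

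An $n$-chain from $x_0$ is a sequence $x_1,\dots,x_n$ of input points with decreasing arrival times in $[0,t]$ and with $x_i-x_{i-1}\in K$. As $t\le d^d$, such a chain exists with probability at most $t^n/n!\le e^{-n}$ for all $n\ge n_0:=8d^d$. Its existence depends only on the input in $x_0+nK$. If no $n$-chain starts from the added points, their acceptance is determined by the input in the corresponding translates of $nK$.

For $n\ge n_0$ and $x\notin2nK$, independence thus gives $|\rho_s^{(2)}(x)-\rho_s^2|\le Ct^2e^{-n}$, and the same holds on the torus. Since $4n_0K$ embeds in the torus, coupling the two inputs gives
\[|\rho_s-\tilde\rho_s|\le Cte^{-n_0},\qquad\sup_{2n_0K}|\rho_s^{(2)}-\tilde\rho_s^{(2)}|\le Ct^2e^{-n_0}.\]
Summing over the shells $2(n+1)K\setminus2nK$, we obtain for all $k\in R^{-1}\Z^d$,
\begin{equation}\label{eq:per}
|\rho_s-\tilde\rho_s|+|\rho_sS_s(k)-\tilde\rho_s\tilde S_s(k)|\le Ct^2\sum_{n\ge n_0}(2n+2)^de^{-n}\le e^{-d}.
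\end{equation}
The same bounds, with $\rho_s^{(2)}\le t^2$, show that $\int|x|\,|\rho_s^{(2)}(x)-\rho_s^2|\,dx\le e^{d^3}$. Hence $\rho_sS_s$ is Lipschitz with constant $Ce^{d^3}$.

\step2 Conclusion.\\
We have $\tilde\rho_s=\int_0^se^r\,\pr{0\in V_r}dr$. Thus~\eqref{eq:dens} follows from Theorem~\ref{th:main}(i) and~\eqref{eq:per}, and~\eqref{eq:jam} follows from $\mu\ge\rho_T$.

For $k\in R^{-1}\Z^d$, the quantity $|\T|\tilde\rho_s\tilde S_s(k)$ is the sum of the variances of $\sum_{z\in\xi_s}\cos(2\pi k\cdot z)$ and $\sum_{z\in\xi_s}\sin(2\pi k\cdot z)$. By Theorem~\ref{th:main}(i)--(ii), it is at most $(1+C\e_d)c_R(s)|\T|$. At $k=k_*$, the two variances coincide by translation invariance and are given by Theorem~\ref{th:main}(iii). Therefore
\[\sup_{k\in R^{-1}\Z^d}\tilde\rho_s\tilde S_s(k)=(1+O(\e_d))\,c_R(s).\]
Every point of $\R^d$ lies within distance $de^{-d^4}$ of $R^{-1}\Z^d$. By Step~1, the same formula thus holds for $\sup_{\R^d}\rho_sS_s$. Since $\hat\kappa$ is $Cd$-Lipschitz, we also have $0\le\lambda-\lambda_R\le e^{-d}$. Dividing by $\rho_s$ and using~\eqref{eq:dens} gives~\eqref{eq:SF}.
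\end{proof}

\appendix
\section{Proof of the geometric estimates}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:geom}]
(i) By the Brunn--Minkowski inequality, each one-dimensional marginal of $\kappa$ is even and nonincreasing on $\R_+$. It is therefore a mixture of uniform laws on centered intervals. Hence $\hat\kappa(k)$ is an average of values of $\frac{\sin x}x$, and $\lambda\le\lambda_*$. A bounded function on $\T$ with nonnegative Fourier coefficients has an absolutely convergent Fourier series. As $\kappa$ has no continuous version, we get $\lambda\ge\lambda_R>0$. Both minima are attained by the Riemann--Lebesgue lemma.

(ii) Let $\omega_j$ be the volume of the unit ball of $\R^j$. For $|K|=1$, the projection inequalities of Zhang~\cite{Zhang} and Petty~\cite{Petty} state that
\[\binom{2d}dd^{-d}\le|\Pi^*K|\le\Big(\frac{\omega_d}{\omega_{d-1}}\Big)^d,\]
with equality on the right for ellipsoids. It remains to recall that $\omega_d/\omega_{d-1}\sim\sqrt{2\pi/d}$.

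(iii) This is due to Schmuckenschl\"ager~\cite{Schmuck}. The function $g(x)=|K\cap(K+x)|$ is even and log-concave, and $g(0)=1$. The right derivative of $r\mapsto g(rx)$ at $0$ is $-\|x\|_{\Pi^*K}$. Hence $g(x)\le\exp(-\|x\|_{\Pi^*K})$, that is, $C_a\subset\log(\frac1a)\,\Pi^*K$.

(iv) Let $0\le\phi\le1$ with $\int\phi=1$, let $q\ge2$, and set $q':=\frac q{q-1}$. Beckner's sharp Hausdorff--Young inequality~\cite{Beckner} reads
\[\|\hat\phi\|_{\mathrm L^q}\le\big(q'^{\,1/q'}q^{-1/q}\big)^{d/2}\|\phi\|_{\mathrm L^{q'}}.\]
Since $\|\phi\|_{\mathrm L^{q'}}\le1$ and $q'^{\,q-1}\le e$, it gives $\int|\hat\phi|^q\le(e/q)^{d/2}$. The choice $\phi=\kappa$ bounds $\sup\kappa_j\le\int|\hat\kappa|^j$. The choice $\phi=\hat\kappa^2$, for which $\hat\phi=g$, bounds $\int g^q$.
\end{proof}

\end{document}
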